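\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\Imm}{Imm}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Second-order Sobolev metrics on spaces of surfaces]{Geodesic completeness of second-order Sobolev metrics on spaces of immersed surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
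\subjclass[2020]{58B20, 58D10, 35A01, 53C21}
\keywords{immersed surfaces, Sobolev metrics, geodesic completeness, critical order, logarithmic Sobolev inequality}

\begin{abstract}
We study reparametrization-invariant Sobolev metrics with constant coefficients on the space of immersions of a closed surface into $\R^d$. Order two is critical for these metrics. We prove that second-order metrics containing the full Hessian are geodesically complete, for every closed surface and in every codimension. Geodesic completeness was previously known for metrics of order at least three with curvature weights, and it fails at order one. The proof rests on a second result: the Sobolev constant of the induced metric is bounded on all metric balls of a certain universal radius, although it can be unbounded on larger balls.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

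\subsection*{Background and motivation}
In shape analysis one compares surfaces by means of a reparametrization-invariant Riemannian metric on a space of immersions \cite{BHM11,HSKCB}. Shooting methods and the transfer of deformations from one surface to another rely on the initial value problem for geodesics. For Sobolev metrics this problem is locally well-posed \cite{BHM11,Mul,BHM20}, and it is natural to ask whether a geodesic can break down in finite time.

Around 2013 Mumford conjectured that it cannot if the order of the metric is high enough; see \cite{BMW} for the history. For closed curves this was proved by Bruveris, Michor and Mumford \cite{BMM} and by Bruveris \cite{Bru}. Bauer, Heslin and Maor \cite{BHeM} then showed that the transition for curves occurs at order $3/2$. The first completeness theorem for surfaces is due to Bauer, Maor and Wirth \cite{BMW}. Their metrics have order at least three and are weighted by the mean curvature, and they ask whether the weights can be removed.

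For surfaces the critical order is two. This is also the order used in the numerical framework \cite{HSKCB}. Since $H^2$ does not embed in $C^1$, there is no Hilbert manifold of $H^2$-immersions on which a second-order metric is strong. The works \cite{Bru,BHeM,BMW} deduce geodesic completeness from metric completeness of such a manifold, so their argument does not reach this order. Here we prove geodesic completeness at order two, without weights.

\subsection*{Main results}
Let $M$ be a closed connected surface, not necessarily orientable, and let $d\ge3$. An immersion $f\colon M\to\R^d$ induces a metric $g$, a covariant derivative $\nabla$ and an area density $\vol$. Our model metric is
\begin{equation}\label{model}
G_f(h,h)=\int_M\big(a_0|h|^2+a_1|\nabla h|^2+a_2|\nabla^2h|^2\big)\vol,
\end{equation}
with constants $a_0,a_2>0$ and $a_1\ge0$. Elastic first-order terms and a multiple of $|\Delta h|^2$ may be added, see \eqref{metric}.

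\begin{theorem*}[Geodesic completeness]
The space $\Imm(M,\R^d)$ of smooth immersions with the metric $G$ is geodesically complete. The geodesic equation is also globally well-posed in $H^l$ for every integer $l\ge4$.
\end{theorem*}

The precise statement is Theorem~\ref{thm:complete}. Under a first-order metric a round sphere can shrink to a point in finite time, so two is the lowest integer order at which such a theorem can hold.

The main difficulty is that the Sobolev inequalities on $(M,g)$ change as the surface moves. They deteriorate if the surface develops a narrow neck or a long thin finger. We measure them by the best constant $N(g)$ in
\begin{equation}\label{GN}
\|w\|_{L^4}^4\le N(g)\,\|w\|_{L^2}^2\big(\|w\|_{L^2}^2+\|\nabla w\|_{L^2}^2\big).
\end{equation}

\begin{theorem*}[The Sobolev constant]
There is a radius $\rho_0>0$, depending only on $d$ and $a_2$, such that $N$ is bounded on every $G$-metric ball of radius $\rho_0$. On the other hand, there are $G$-metric balls on which $N$ is unbounded.
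\end{theorem*}

This is Theorem~\ref{thm:sob}. Because $\rho_0$ does not depend on the center, $N$ is bounded along every path of finite length. Along a geodesic, an energy estimate and a logarithmic inequality of Brezis--Gallouet type \cite{BG} then exclude blowup.

\subsection*{Comparison with earlier work}
We follow the strategy of \cite{BHeM}, which goes back to \cite{BMM,Bru}. One differentiates geometric quantities along a path, in a suitable order, so that each satisfies a Gr\"onwall inequality once the previous ones are under control. For curves the first such quantity is the length, which determines the Sobolev constant. In \cite{BMW} the Sobolev inequality comes from the Michael--Simon inequality, and the weights absorb the resulting curvature terms.

We use two quantities, both defined by maximization problems. The first, $\K$, measures the Gauss curvature in a weak norm. It satisfies a linear Gr\"onwall inequality whose proof needs no Sobolev inequality. The reason is that wherever $\nabla h$ is large it defines an almost parallel frame, so that a surface can be stretched quickly only where it is almost flat. The second, $\sigma$, is the defect in a logarithmic Sobolev inequality. Its first variation is a divergence-free tensor paired with $\nabla h$. An integration by parts replaces $\nabla h$ by $\nabla^2h$, and smallness of $\K$ gives the integrability needed to close the estimate.

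Writing the curvature as a divergence by means of a frame is a classical device \cite{Hel}. The use of an entropy to propagate Sobolev inequalities along a family of metrics comes from the Ricci flow \cite{Per,Zha}. For $\Diff(\mathbb S^1)$, completeness at the critical order is due to Preston and Washabaugh \cite{PW} and to Bauer, Kolev and Preston \cite{BKP}; there the underlying geometry does not move.

\subsection*{Future directions}
Our proof needs $a_2>0$. It covers the metrics of \cite{HSKCB} with $a_0>0$ once any positive multiple of the Hessian term is added, but it does not cover metrics whose only second-order term is $|\Delta h|^2$. It also uses $\dim M=2$ in an essential way, and we make no claim about Mumford's conjecture in higher dimensions. Curved ambient spaces and a description of the metric completion are natural next questions.

\subsection*{Structure of the paper}
Section~\ref{sec:prelim} collects the functional inequalities and the local theory of the geodesic equation. Section~\ref{sec:sob} treats the Sobolev constant and Section~\ref{sec:complete} treats completeness. Two auxiliary results of a standard nature are proved in the appendix.

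\section{Preliminaries}\label{sec:prelim}

\subsection{Sobolev inequalities on surfaces}
Let $g$ be a smooth metric on $M$, with Gauss curvature $K$ and Laplacian $\Delta=\tr\nabla^2$. Integrals, the area $|U|$ of a set $U$, and the norms $\|\cdot\|_q=\|\cdot\|_{L^q}$ refer to $g$. We write $\|w\|_{1,2}^2=\|w\|_2^2+\|\nabla w\|_2^2$. Besides the constant $N(g)$ of \eqref{GN}, we consider
\begin{equation}\label{sigma}
\sigma(g)=\sup\Big\{\int\big(w^2\log w^2-|\nabla w|^2\big)\ :\ w\in H^1(M),\ \|w\|_2=1\Big\}.
\end{equation}
Note that $N$ is continuous under uniform convergence of Riemannian metrics.

\begin{lemma}\label{lem:ineq}
The following hold on $(M,g)$.
\begin{enumerate}[(i)]
\item $N(\lambda g)\le N(g)\le\lambda N(\lambda g)$ for every constant $\lambda\ge1$.
\item If $\|w\|_2=1$, then $\int w^2\log w^2\le\log N(g)+\log(1+\|\nabla w\|_2^2)$. In particular, $\sigma(\lambda g)\le\log N(g)$ for all $\lambda\ge1$.
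\item If $\sigma(\lambda g)\le s$ for all $\lambda\ge1$, then $N(g)\le256\,e^{s+1}$.
\item If $N(g)\le N$ and $q>2$, then for every smooth tensor field $u$ and every integer $J\ge0$,
\[
\|u\|_\infty\le C(N,q)\big(\|u\|_2+\sqrt J\,\|\nabla u\|_2+2^{-J(1/2-1/q)}\|\nabla u\|_q\big).
\]
\end{enumerate}
\end{lemma}

The proof, which uses the truncation method of \cite{BCLS}, is in the appendix. We also use three published results.

\emph{Rothaus' theorem} \cite{Rot}. The supremum in \eqref{sigma} is attained by a smooth function $w>0$, which satisfies
\begin{equation}\label{EL}
\Delta w+w\log w^2=\sigma(g)\,w.
\end{equation}

\emph{The Michael--Simon inequality} \cite{MS}. If $g$ is induced by an immersion $f$ into $\R^d$, then $\|u\|_2\le C\int(|\nabla u|+|u||\Delta f|)$ with a universal constant $C$. Taking $u=w^2$, we obtain a universal constant $N_0\ge1$ such that
\begin{equation}\label{MS}
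\|\nabla^2f\|_\infty\le1\quad\Longrightarrow\quad N(g)\le N_0.
\end{equation}

\emph{Hamilton's interpolation inequality} \cite[Corollary 12.6]{Ham}. For a smooth tensor field $u$ and $n=1,2$,
\begin{equation}\label{Ham}
\|\nabla^nu\|_{6/n}\le C\|u\|_\infty^{1-n/3}\|\nabla^3u\|_2^{n/3},
\end{equation}
where $C$ does not depend on $g$.

\subsection{Riemannian geometry of immersed surfaces}
Fix a smooth background metric $\bar g$. The norms of $H^l=H^l(M,\R^d)$ and $C^2$ refer to $\bar g$. For $l\ge4$ let $\I^l\subset H^l$ be the open set of immersions, and let $\I^\infty=\Imm(M,\R^d)$.

For an immersion $f$ with induced metric $g$ we have $|\nabla f|^2=2$, and $\nabla^2f$ is the second fundamental form. The symbol $*$ denotes a linear combination of contractions with constant coefficients. Along a path with velocity $h=\partial_tf$, the metric, the density and the Christoffel symbols satisfy
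\begin{equation}\label{var}
\begin{gathered}
\dot g_{ij}=\ip{\nabla_ih,\nabla_jf}+\ip{\nabla_jh,\nabla_if},\qquad \partial_t\vol=\tfrac12\tr\dot g\ \vol,\\
\dot\Gamma=\nabla^2h*\nabla f+\nabla h*\nabla^2f.
\end{gathered}
\end{equation}

We consider the metrics
\begin{equation}\label{metric}
G_f(h,h)=\int\big(a_0|h|^2+Q(\nabla f,\nabla h)+a_2|\nabla^2h|^2+a_3|\Delta h|^2\big).
\end{equation}
Here $Q\ge0$ is a linear combination, with constant coefficients, of complete contractions of $\nabla h\otimes\nabla h\otimes(\nabla f)^{\otimes n}$, $n\ge0$. Unless stated otherwise, $a_0,a_2>0$ and $a_3\ge0$. This class includes \eqref{model} and allows all first-order terms of \cite{HSKCB}. Since $\|\nabla h\|_2^2\le\|h\|_2\|\Delta h\|_2$, the metric controls $\|h\|_2$, $\|\nabla h\|_2$ and $\|\nabla^2h\|_2$, uniformly in $f$.

Assign the \emph{weight} $j-1$ to $\nabla^jh$ and to $\nabla^jf$, for $j\ge1$. We write $\T^\alpha_n$ for any linear combination of contractions of products of such factors that have total weight $n$ and degree $\alpha$ in $h$. Thus $\nabla\T_n^\alpha=\T_{n+1}^\alpha$ and $\dot\Gamma=\T^1_1$, and the Gauss equation gives $K=\T^0_2$.

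Integration by parts gives $G_f(h,k)=\int\ip{P_fh,k}$, where
\begin{equation}\label{P}
P_fh=(a_2+a_3)\Delta^2h+a_2\Div(K\nabla h)+\T^1_1+a_0h.
\end{equation}
By \eqref{var}, the derivative of $f\mapsto G_f(h,h)$ in a direction $k$ is
\[
\int\Big(\T^2_1*\nabla^2k+(\T^2_2+\T^2_0)*\nabla k+a_0|h|^2\ip{\nabla f,\nabla k}\Big).
\]
This equals $\int\ip{F,k}$, where
\begin{equation}\label{F}
F=\T^2_3+\T^2_1-a_0\Div(|h|^2\nabla f).
\end{equation}
The geodesic equation, that is, the Euler--Lagrange equation of the path energy, is therefore
\begin{equation}\label{geo}
\partial_tf=h,\qquad\partial_t(P_fh\ \vol)=\tfrac12F\ \vol.
\end{equation}

\begin{proposition}\label{prop:local}
Let $l\ge4$ be an integer. In the variables $f$ and $\mu=P_fh\ \vol/\vol_{\bar g}$, equation \eqref{geo} is a smooth ordinary differential equation on $\I^l\times H^{l-4}$, and $(f,h)\mapsto(f,\mu)$ is a diffeomorphism from $\I^l\times H^l$ onto this set. The maximal interval of existence is the same in $H^l$ as in $H^4$. In particular, smooth data give smooth solutions on that interval.
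\end{proposition}

Results of this kind are known \cite{BHM11,Mul,BHM20}. We give the short proof for \eqref{metric} in the appendix. As usual, $G_f(h,h)$ is constant along solutions.

\section{The Sobolev Constant on Metric Balls}\label{sec:sob}

This section concerns arbitrary smooth paths $t\mapsto f_t$ in $\Imm(M,\R^d)$. We write $h=\partial_tf$ and $\beta(t)=\|\nabla^2h\|_2$. Because $\dim M=2$, the function $\beta$ is unchanged when the path is multiplied by a constant.

\begin{theorem}\label{thm:sob}
There are constants $\varepsilon_0,C>0$, depending only on $d$, for which the first of the following statements holds.
\begin{enumerate}
\item If $\int_0^T\beta\,dt\le\varepsilon_0$, then for all $t\in[0,T]$,
\[
N(g_t)\le C\big(1+\|\nabla^2f_0\|_\infty^2+\|K_0\|_2^2\big).
\]
In particular, $N$ is bounded on every $G$-metric ball of radius $\rho_0=\varepsilon_0\sqrt{a_2}$.
\item If $f_0$ embeds a nonempty open subset of $M$ into a plane, then $N$ is unbounded on some $G$-metric ball centered at $f_0$.
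\end{enumerate}
\end{theorem}

We will twice differentiate a maximum, using the following observation.

\begin{lemma}\label{lem:max}
Let $\Phi(t)=\max_u\mathcal J(t,u)$ be attained at $u_t$. Suppose that, on each compact interval $I$, the functions $\mathcal J(\cdot,u_s)$, $s\in I$, are $C^1$ and uniformly Lipschitz. Then $\Phi$ is locally Lipschitz, and $\Phi'(t)=(\partial_t\mathcal J)(t,u_t)$ for almost every $t$.
\end{lemma}

\begin{proof}
On $I$ we have $\Phi=\sup_{s\in I}\mathcal J(\cdot,u_s)$, and $\Phi-\mathcal J(\cdot,u_t)$ has a minimum at $t$.
\end{proof}

The next lemma expresses the curvature as a divergence in two ways.

\begin{lemma}\label{lem:div}
\begin{enumerate}[(i)]
\item Let $X$ be a smooth vector field, and on $\{X\ne0\}$ set
\[
Z=\frac{(\Div X)X-\nabla_XX}{|X|^2}.
\]
Then $|Z|\le|\nabla X|/|X|$, and $\int K\varphi=\int\ip{Z,\nabla\varphi}$ for all $\varphi\in H^1(M)$ with compact support in $\{X\ne0\}$.
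\item Along a path, $\partial_t(K\,\vol)=\Div U\ \vol$, where
\[
U_i=\ip{\Delta h,\nabla_if}-\ip{\nabla_i\nabla_jh,\nabla^jf}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) With $e=X/|X|$ we have $Z=(\Div e)e-\nabla_ee$. Hence $|Z|=|\nabla e|\le|\nabla X|/|X|$. The Ricci identity gives
\[
-\Div Z=K+\tr\big((\nabla e)^2\big)-(\Div e)^2=K-2\det\nabla e.
\]
The determinant vanishes because $\nabla e$ takes values in $e^\perp$.

(ii) On a surface, $2\partial_t(K\,\vol)=\nabla^i(\nabla^j\dot g_{ij}-\nabla_i\tr\dot g)\,\vol$. By \eqref{var}, the expression in brackets is $U_i+U_i'$, where $U'$ is obtained from $U$ by exchanging $f$ and $h$. Moreover,
\[
U_i-U_i'=\nabla^j\big(\ip{\nabla_jh,\nabla_if}-\ip{\nabla_ih,\nabla_jf}\big).
\]
This is the divergence of a two-form, so $\Div U'=\Div U$.
\end{proof}

Our first geometric quantity is
\begin{equation}\label{K}
\K(g)=\max\Big\{\int K\psi-\tfrac12\|\psi\|_{1,2}^2\ :\ \psi\in H^1(M),\ |\psi|\le1\Big\}.
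\end{equation}
The maximum is attained, by concavity and coercivity. Clearly $0\le\K(g)\le\frac12\|K\|_2^2$. Since $K\,\vol$ and the Dirichlet integral are scale-invariant, $\K(\lambda g)\le\K(g)$ for $\lambda\ge1$.

\begin{lemma}\label{lem:K}
Along every path, $\K(g_t)$ is locally Lipschitz and satisfies
\[
\Big|\frac{d}{dt}\K(g_t)\Big|\le C(d)\,\beta\,\big(1+\K(g_t)\big)\qquad\text{for almost every }t.
\]
\end{lemma}

\begin{proof}
Let $\psi$ be the maximizer at time $t$, and put $\mathfrak e=|\nabla\psi|^2+\psi^2$. If $\eta\ge0$ is Lipschitz, then $(1-\epsilon\eta)\psi$ is admissible in \eqref{K} for small $\epsilon>0$. Differentiating at $\epsilon=0$ gives
\begin{equation}\label{compete}
\int\eta\,\mathfrak e\le\int K\eta\psi-\int\psi\ip{\nabla\psi,\nabla\eta}.
\end{equation}
For $\eta=1$ this shows that $\int\mathfrak e\le2\K$. The maximizers are thus bounded in $H^1$ on compact time intervals, and Lemma~\ref{lem:max} applies. By Lemma~\ref{lem:div}(ii) and \eqref{var},
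\begin{equation}\label{Kdot}
\Big|\frac{d}{dt}\K\Big|\le C\beta\|\nabla\psi\|_2+C\int|\nabla h|\,\mathfrak e.
\end{equation}

It remains to estimate the last integral. If $\beta=0$, then $h$ is constant and the integral vanishes. Otherwise let $X$ be the gradient of one component of $h$, so that $\|\nabla X\|_2\le\beta$, and take $\eta=(|X|-\beta)_+$. On the support of $\eta$ we have $|X|\ge\beta$, $\eta\le|X|$ and $|\nabla\eta|\le|\nabla X|$. Lemma~\ref{lem:div}(i) and $|\psi|\le1$ give
\[
\int K\eta\psi=\int\ip{Z,\eta\nabla\psi+\psi\nabla\eta}
\le\int\Big(|\nabla X||\nabla\psi|+\frac{|\nabla X|^2}{\beta}\Big)\le\beta\big(\|\nabla\psi\|_2+1\big).
\]
The last term of \eqref{compete} is at most $\beta\|\nabla\psi\|_2$ in absolute value. Since $|X|\le\beta+\eta$, we conclude that
\[
\int|X|\,\mathfrak e\le\beta\Big(\int\mathfrak e+2\|\nabla\psi\|_2+1\Big)\le C\beta(1+\K).
\]
Summing over the components of $h$ and inserting the result in \eqref{Kdot} completes the proof.
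\end{proof}

We turn to the entropy $\sigma$. When $\K$ is small, its maximizers are localized and have a highly integrable gradient.

\begin{lemma}\label{lem:w}
Let $f$ be a smooth immersion, and let $N\ge1$. Suppose that
\begin{equation}\label{hyp}
N(g)\le N,\qquad\K(g)\le\frac1{8e^7N},\qquad\sigma(g)\ge0.
\end{equation}
Let $w>0$ be a maximizer in \eqref{sigma}, and put $\bar f=\int w^2f\in\R^d$ and $r=|f-\bar f|$. Then
\[
\|w\|_\infty+\int r^2\big(w^2+|\nabla w|^4\big)\le C(N).
\]
\end{lemma}

\begin{proof}
All constants in this proof depend only on $N$. Write $\sigma=\sigma(g)$ and $D=\|\nabla w\|_2^2$. By Lemma~\ref{lem:ineq}(ii),
\begin{equation}\label{D}
\sigma\le\log N+\log(1+D)-D.
\end{equation}
Since $\sigma\ge0$, both $\sigma$ and $D$ are bounded.

\emph{Step 1: localization.} Let $\nu$ be the probability measure $w^2\vol$. For Lipschitz $\varphi$, equation \eqref{EL} gives
\[
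\int|\nabla(\varphi w)|^2=\int|\nabla\varphi|^2d\nu+\int\varphi^2(\log w^2-\sigma)\,d\nu.
\]
If $\int\varphi^2d\nu=1$, we may use $\varphi w$ as a competitor in \eqref{sigma}, and we obtain
\[
\int\varphi^2\log\varphi^2\,d\nu\le\int|\nabla\varphi|^2d\nu.
\]
Expanding to second order around $\varphi=1$ yields, for all Lipschitz $u$,
\begin{equation}\label{Poinc}
\Var_\nu(u)\le\tfrac12\int|\nabla u|^2d\nu.
\end{equation}
Let $m_n=\int r^nd\nu$. Applying \eqref{Poinc} to the components of $f$ gives $m_2\le1$. Since $|\nabla r|\le1$, applying it to $r^n$ gives $m_{2n}\le m_n^2+\frac{n^2}2m_{2n-2}$. Taking $n=2,3,4$ in turn, and using $m_3\le m_4^{3/4}$, we see that $m_4$, $m_6$ and $m_8$ are bounded.

The function $\log w^2$ has $\nu$-mean $\sigma+D$, and by \eqref{Poinc} its variance is at most $2D$. Hence $\|w\log w^2\|_2\le C$, and \eqref{EL} gives
\begin{equation}\label{Lap}
\|\Delta w\|_2\le C.
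\end{equation}

\emph{Step 2: the gradient.} Put $X=\nabla w$ and $V(s)=|\{|X|>s\}|$, so that $V(s)\le D/s^2$. The vector field of Lemma~\ref{lem:div}(i) is now
\[
Z=\frac{\Delta w}{|X|^2}\,X-\nabla\log|X|.
\]
For $s>0$ let $\psi=\min\{\log_+(|X|/s),1\}$. Then $\ip{\nabla\log|X|,\nabla\psi}=|\nabla\psi|^2$ almost everywhere on $\{X\neq0\}$. Lemma~\ref{lem:div}(i), together with \eqref{K} applied to $-\psi$, gives
\begin{align*}
\|\nabla\psi\|_2^2&=\int\frac{\Delta w}{|X|^2}\ip{X,\nabla\psi}-\int K\psi\\
&\le s^{-1}\|\Delta w\|_2\|\nabla\psi\|_2+\K+\tfrac12\|\nabla\psi\|_2^2+\tfrac12V(s).
\end{align*}
By \eqref{Lap} and Young's inequality, $\|\psi\|_{1,2}^2\le4\K+Cs^{-2}$. Now \eqref{GN} and \eqref{hyp} yield
\[
V(es)\le\|\psi\|_4^4\le NV(s)\big(4\K+Cs^{-2}\big)\le e^{-7}V(s)
\]
for all $s\ge s_0=s_0(N)$. Consequently,
\[
\int|\nabla w|^6\le s_0^4D+\sum_{j\ge0}(e^{j+1}s_0)^6e^{-7j}V(s_0)\le C.
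\]
Lemma~\ref{lem:ineq}(iv), with $J=0$ and $q=6$, then bounds $\|w\|_\infty$.

\emph{Step 3: the weighted estimate.} Integrating by parts,
\begin{align*}
\int r^4|\nabla w|^2&=-\int r^4w\,\Delta w-4\int r^3w\ip{\nabla r,\nabla w}\\
&\le m_8^{1/2}\|\Delta w\|_2+4m_6^{1/2}D^{1/2}\le C.
\end{align*}
Therefore $\int r^2|\nabla w|^4\le\big(\int r^4|\nabla w|^2\big)^{1/2}\big(\int|\nabla w|^6\big)^{1/2}\le C$.
\end{proof}

\begin{lemma}\label{lem:sigma}
Along every path, $\sigma(g_t)$ is locally Lipschitz. For almost every $t$ at which $g_t$ satisfies \eqref{hyp},
\[
\Big|\frac d{dt}\sigma(g_t)\Big|\le C(N)\,\beta.
\]
\end{lemma}

\begin{proof}
We have $\sigma(g_t)=\max_{w\ne0}\mathcal J(t,w)$, where
\[
\mathcal J(t,w)=\|w\|_2^{-2}\int\big(w^2\log w^2-|\nabla w|^2\big)-\log\|w\|_2^2
\]
is computed with $g_t$. Constant functions show that $\sigma\ge-\log|M|$. By \eqref{D}, with $N(g_t)$ in place of $N$, the normalized maximizers are bounded in $H^1$ on compact time intervals. So Lemma~\ref{lem:max} applies. For almost every $t$ it gives $\frac d{dt}\sigma=\int\ip{S,\dot g}$, where
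\[
S=dw\otimes dw+\tfrac12\big(w^2\log w^2-|\nabla w|^2-(\sigma+1)w^2\big)g
\]
and $w$ is a normalized positive maximizer. By \eqref{EL},
\[
\Div S=(\Delta w+w\log w^2-\sigma w)\,dw=0.
\]
Using \eqref{var} and integrating by parts, we find
\[
\frac d{dt}\sigma=2\int S^{ij}\ip{\nabla_ih,\nabla_jf}=-2\int S^{ij}\ip{\nabla_i\nabla_jh,f-\bar f}.
\]
Under \eqref{hyp}, both $w$ and $\sigma$ are bounded, so $|S|\le C(|\nabla w|^2+w)$. Lemma~\ref{lem:w} then gives $\|rS\|_2\le C(N)$, and the claim follows from the Cauchy--Schwarz inequality.
\end{proof}

We can now prove the theorem of this section.

\begin{proof}[Proof of Theorem~\ref{thm:sob}]
(1) Put $N_1=512e^2N_0$, with $N_0$ as in \eqref{MS}. Assume first that
\begin{equation}\label{norm}
\|\nabla^2f_0\|_\infty\le1,\qquad\|K_0\|_2\le\varepsilon_0.
\end{equation}
By Lemma~\ref{lem:K} and Gr\"onwall's inequality,
\[
1+\K(g_t)\le(1+\varepsilon_0^2/2)\,e^{C(d)\varepsilon_0}.
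\]
We choose $\varepsilon_0$ so small that this forces $\K(g_t)\le(8e^7N_1)^{-1}$ on $[0,T]$, and also so small that $C(N_1)\varepsilon_0\le1$ for the constant of Lemma~\ref{lem:sigma}.

By \eqref{MS}, $N(g_0)\le N_0$. Suppose that $N(g_t)\le N_1$ on an interval $[0,t_1]$. Fix $\lambda\ge1$ and consider the path $\sqrt\lambda f_t$. It has the same $\beta$, and its metrics $\lambda g_t$ satisfy the first two conditions of \eqref{hyp} on $[0,t_1]$, with $N=N_1$. Applying Lemma~\ref{lem:sigma} to this path, and Lemma~\ref{lem:ineq}(ii) at $t=0$, we get
\[
\max\{\sigma(\lambda g_t),0\}\le\log N_0+C(N_1)\varepsilon_0\le\log N_0+1\qquad\text{on }[0,t_1].
\]
As $\lambda\ge1$ was arbitrary, Lemma~\ref{lem:ineq}(iii) gives $N(g_t)\le256e^2N_0=N_1/2$ on $[0,t_1]$. By continuity of $t\mapsto N(g_t)$, it follows that $N(g_t)\le N_1$ on all of $[0,T]$.

For a general path, let $\lambda=\max\{1,\|\nabla^2f_0\|_\infty^2,\varepsilon_0^{-2}\|K_0\|_2^2\}$. Then $\sqrt\lambda f_t$ satisfies \eqref{norm}, and Lemma~\ref{lem:ineq}(i) gives $N(g_t)\le\lambda N_1$. The assertion about balls follows from $G_f(h,h)\ge a_2\beta^2$.

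(2) Choose coordinates $(x,y,z)$ on a three-dimensional affine subspace, so that the planar piece is a neighborhood of the origin in $\{z=0\}$. Fix an isotopy of the unit disc, stationary near its boundary, that pushes out a finger. We arrange that the part of the final disc in $\{z\ge1\}$ consists of the cylinder $\{x^2+y^2=\frac14,\ 1\le z\le2\}$ and a cap in $\{z\ge2\}$. Apply this isotopy to $f_0$ at a small scale $\delta$. The terms of order zero, one and two in $G$ scale like $\delta^4$, $\delta^2$ and $1$. Hence the length of this path is bounded independently of $\delta$.

Next let $\chi$ be smooth, with $\chi=0$ on $(-\infty,\frac14]$ and $\chi=1$ on $[\frac34,\infty)$. Move the finger with velocity $h=\chi((z-\delta)/\ell)\,\partial_z$, where $\ell\in[\delta,1]$ is the time parameter. At time $\ell$ the cylinder has radius $\delta/2$ and length $\ell$, and $|\nabla^jh|\le C\ell^{-j}$ on it. The cap, which has area at most $C\delta^2$, is translated. Thus $G(h,h)\le C\delta\ell^{-3}$, and this second path has length at most
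\[
C\sqrt\delta\int_\delta^1\ell^{-3/2}d\ell\le2C.
\]
The final surface contains a cylinder of radius $\delta/2$ and length $1$. Testing \eqref{GN} with a fixed bump function of $z-\delta$ on this cylinder gives $N\ge c/\delta$. Now let $\delta\to0$.
\end{proof}

\section{Completeness Properties}\label{sec:complete}

We now apply Theorem~\ref{thm:sob} to geodesics.

\begin{theorem}\label{thm:complete}
Let $G$ be given by \eqref{metric}, with $a_0>0$.
\begin{enumerate}
\item Let $a_2>0$ and $a_3\ge0$, and let $l\ge4$ be an integer or $l=\infty$. For every $(f_0,h_0)\in\I^l\times H^l$, the geodesic with these initial data exists in $\I^l$ for all $t\in\R$.
\item If $a_2=a_3=0$, then $(\Imm(\mathbb S^2,\R^d),G)$ is geodesically incomplete.
\end{enumerate}
\end{theorem}

Horizontal geodesics stay horizontal \cite{BHM11}. Part (1) therefore also gives global existence for the geodesics on the shape space $\Imm(M,\R^d)/\Diff(M)$ that are obtained by projecting them. Part (2) is the known example of shrinking spheres \cite{BHM11}, and is included to show that the order cannot be lowered.

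The proof of (1) rests on an a priori estimate for
\[
\Theta(f,h)=\|f\|_{H^4}+\|h\|_{H^4}+\sup_M|g^{-1}|_{\bar g}.
\]

\begin{proposition}\label{prop:apriori}
Let $f$ be a smooth geodesic on $[0,T]$ with $N(g_t)\le N$ for all $t$. Then $\Theta(f_t,h_t)$ is bounded on $[0,T]$ by a constant that depends only on $M$, $\bar g$, $G$ and upper bounds for $T$, $N$ and $\Theta(f_0,h_0)$.
\end{proposition}

Until the end of its proof, $C$ denotes constants with this dependence. Put
\begin{gather*}
L=\|\nabla h\|_\infty,\qquad A=\|\nabla^4h\|_2,\qquad B=\|\nabla^4f\|_2,\qquad p=P_fh,\\
E=\big(e^2+\|p\|_2^2+B^2\big)^{1/2}.
\end{gather*}

\begin{lemma}\label{lem:terms}
Under the assumptions of Proposition~\ref{prop:apriori}, for $\alpha=1,2$,
\begin{gather}
|M|+\|h\|_\infty+\|h\|_2+\|\nabla h\|_2+\|\nabla^2h\|_2\le C,\qquad\|\nabla^2f\|_2\le C(1+B),\label{low}\\
\|\T_3^\alpha\|_2\le CL^{\alpha-1}(A+LB),\qquad\|\T_1^\alpha\|_2\le C(1+L)^\alpha(1+B).\label{terms}
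\end{gather}
\end{lemma}

\begin{proof}
The $L^2$-norms of $h$, $\nabla h$ and $\nabla^2h$ are bounded because the speed is constant. By \eqref{var}, $|\frac d{dt}|M||\le C|M|^{1/2}\|\nabla h\|_2$, so the area is bounded. Inequality \eqref{GN}, applied to $|\nabla h|$, bounds $\|\nabla h\|_4$. Lemma~\ref{lem:ineq}(iv) then bounds $\|h\|_\infty$.

Applying \eqref{Ham} to $\nabla h$ and to $\nabla f$ gives, for $n=0,1,2,3$,
\begin{equation}\label{interp}
\|\nabla^{1+n}h\|_{6/n}\le CL^{1-n/3}A^{n/3},\qquad\|\nabla^{1+n}f\|_{6/n}\le CB^{n/3}.
\end{equation}
In particular $\|\nabla^2f\|_2\le C|M|^{1/3}B^{1/3}$, which completes \eqref{low}.

Consider a monomial of $\T_3^\alpha$, and let $3\theta$ be the weight carried by its factors involving $h$. By H\"older's inequality and \eqref{interp}, its $L^2$-norm is at most
\begin{equation}\label{mono}
CL^{\alpha-1}A^\theta(LB)^{1-\theta}.
\end{equation}
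This gives the first part of \eqref{terms}. The second follows from \eqref{low}, since a monomial of weight one contains exactly one second derivative.
\end{proof}

The next estimate replaces elliptic regularity. Its constant involves no bound on the curvature.

\begin{lemma}\label{lem:elliptic}
Under the assumptions of Proposition~\ref{prop:apriori}, $A\le C(1+L)E$.
\end{lemma}

\begin{proof}
Put $R=A^{2/3}(LB)^{1/3}+LB$. Since $K=\T_2^0$, estimates \eqref{interp} and \eqref{mono} give
\begin{gather*}
\big\||K||\nabla^2h|\big\|_2+\big\||\nabla K||\nabla h|\big\|_2\le C\big(A^{1/3}(LB)^{2/3}+LB\big)\le CR,\\
\int|K|\big(|\nabla^3h|^2+|\nabla^2h||\nabla^4h|\big)\le CA^{4/3}(LB)^{2/3}\le CR^2.
\end{gather*}
For a tensor field $u$, integration by parts and the Ricci identity yield
\[
\|\nabla^2u\|_2^2\le\|\Delta u\|_2^2+C\int|K|\big(|\nabla u|^2+|u||\nabla^2u|\big).
\]
We apply this to $u=\nabla^2h$ and to $u=\Delta h$, and we use
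\[
\Delta\nabla^2h=\nabla^2\Delta h+K*\nabla^2h+\nabla K*\nabla h.
\]
The result is $A\le C(\|\Delta^2h\|_2+R)$. By \eqref{P} and Lemma~\ref{lem:terms},
\[
\|\Delta^2h\|_2\le C\big(\|p\|_2+R+(1+L)(1+B)\big).
\]
Young's inequality lets us absorb the factor $A^{2/3}$ in $R$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
\emph{Step 1: the energy inequality.} By \eqref{geo}, $\partial_tp=\frac12F-\frac12(\tr\dot g)\,p$. By \eqref{F} and Lemmas~\ref{lem:terms} and~\ref{lem:elliptic}, $\|F\|_2\le C(1+L)^2E$. Since $|\dot g|\le CL$,
\[
\frac d{dt}\|p\|_2^2\le C(1+L)^2E^2.
\]
Next, $\partial_t\nabla u=\nabla\partial_tu+\dot\Gamma*u$ for tensor fields $u$. Starting from $\partial_t\nabla f=\nabla h$, induction gives $\partial_t\nabla^4f=\T^1_3$. Hence
\[
\frac d{dt}B^2\le CB(A+LB)\le C(1+L)E^2.
\]
Together, these inequalities show that
\begin{equation}\label{energy}
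\frac d{dt}\log E\le C(1+L)^2.
\end{equation}

\emph{Step 2: the logarithmic inequality.} By \eqref{interp} and Lemma~\ref{lem:elliptic},
\[
\|\nabla^2h\|_6\le CL^{2/3}A^{1/3}\le C(1+L)E^{1/3}.
\]
Lemma~\ref{lem:ineq}(iv), with $u=\nabla h$ and $q=6$, and \eqref{low} give
\[
L\le C_1\big(1+\sqrt J+2^{-J/3}(1+L)E^{1/3}\big)
\]
for all $J\ge0$, where we may take $C_1\ge1$. Choose the least $J$ with $2^J\ge(2C_1)^3E$. Since $E\ge e$, we obtain $(1+L)^2\le C\log E$. So \eqref{energy} becomes
\[
\frac d{dt}\log E\le C\log E.
\]
As $E(0)\le C$, the quantities $E$, $L$, $A$ and $B$ are all bounded on $[0,T]$.

\emph{Step 3: passing to the fixed norms.} Since $L$ is bounded, the metrics $g_t$ are uniformly equivalent to $\bar g$. By \eqref{interp} and Lemma~\ref{lem:ineq}(iv) with $q=3$, the norms $\|\nabla^2h\|_\infty$ and $\|\nabla^2f\|_\infty$ are bounded. By \eqref{var}, so is $\dot\Gamma$, and hence so is the difference between $\nabla$ and the background connection $\bar\nabla$. Thus $f$ and $h$ are bounded in $C^2$.

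Expressed through $\bar\nabla$, the difference $\nabla^4h-\bar\nabla^4h$ is a sum of products of derivatives of total weight at most three, with coefficients that are smooth functions of $x\in M$ and $df$. Each product has at most one factor of order three or four, and $\bar\nabla^4h$ does not occur. Therefore
\[
\|h\|_{H^4}\le C\big(1+A+\|f\|_{H^4}+\|h\|_{H^3}\big).
\]
By interpolation, $\|h\|_{H^4}\le C(1+\|f\|_{H^4})$. Since $\partial_tf=h$, Gr\"onwall's inequality bounds both norms.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:complete}]
(1) By Proposition~\ref{prop:local} and time reversal, it suffices to treat $l=4$ and positive times. Suppose that a geodesic of speed $v$ has a finite maximal time of existence $T$. Choose $t_0\in[0,T)$ with $(T-t_0)(v+1)\le\rho_0$. This is where we use that $\rho_0$ does not depend on the surface.

Approximate $(f_{t_0},h_{t_0})$ in $H^4$ by smooth data of speed at most $v+1$, and let $f^n$ be the corresponding smooth geodesics. Fix $T'\in(t_0,T)$. By Proposition~\ref{prop:local}, for large $n$ the geodesic $f^n$ exists on $[t_0,T']$, and $(f^n,\partial_tf^n)\to(f,h)$ in $H^4$ there. Its length on this interval is at most $\rho_0$. Since $H^4\subset C^2$, Theorem~\ref{thm:sob}(1) bounds $N$ along $f^n$, independently of $n$ and $T'$. Proposition~\ref{prop:apriori} then bounds $\Theta$ along $f^n$, again independently of $n$ and $T'$. Passing to the limit, we see that $\Theta(f_t,h_t)$ is bounded on $[t_0,T)$.

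It follows from \eqref{F} and \eqref{geo} that $(\partial_tf,\partial_t\mu)$ is bounded in $H^4\times L^2$. So $(f_t,\mu_t)$ converges in this space as $t\to T$. The limit of $f_t$ is an immersion, because $g_t^{-1}$ is bounded. By Proposition~\ref{prop:local} the geodesic continues past $T$, which is a contradiction.

(2) Let $\iota\colon\mathbb S^2\to\R^3\subset\R^d$ be the inclusion, and consider paths $f_t=r(t)\iota$ with $r>0$. Along them
\[
G_f(h,h)=(4\pi a_0r^2+c)\,\dot r^2
\]
for a constant $c\ge0$. By equivariance under $O(3)\times O(d-3)$, both sides of the second equation in \eqref{geo} are multiples of $\iota\,\vol$. So $f$ is a geodesic exactly when $r$ is a geodesic of this one-dimensional metric. The interval $0<r\le1$ has finite length, so there is a geodesic that reaches $r=0$ in finite time.
\end{proof}

\appendix
\section{Functional inequalities and local well-posedness}

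\begin{proof}[Proof of Lemma~\ref{lem:ineq}]
(i) Replacing $g$ by $\lambda g$ multiplies $\|w\|_4^4$ and $\|w\|_2^2$ by $\lambda$ and leaves $\|\nabla w\|_2$ unchanged.

(ii) Jensen's inequality for the measure $w^2\vol$ gives $\int w^2\log w^2\le\log\int w^4$. Now use \eqref{GN}. The second claim follows from $\log(1+D)\le D$ and (i).

(iii) Let $\|w\|_2=1$ and $D=\|\nabla w\|_2^2$. Using $\lambda^{-1/2}w$ as a competitor for $\sigma(\lambda g)$ gives
\[
\int w^2\log w^2\le s+\log\lambda+D/\lambda.
\]
By Jensen's inequality, the left side is at least $-\log|\{w\ne0\}|$. Taking $\lambda=1+D$ and using homogeneity, we get
\begin{equation}\label{FK}
\|w\|_2^2\le e^{s+1}\,|\{w\ne0\}|\,\|w\|_{1,2}^2\qquad\text{for all }w\in H^1(M).
\end{equation}
Now let $w\ge0$. For $j\in\mathbb Z$ put $w_j=\min\{(w-2^j)_+,2^j\}$ and $V_j=|\{w>2^j\}|$. Then $4^jV_j\le\|w\|_2^2$ and $\sum_j\|w_j\|_{1,2}^2\le\|w\|_{1,2}^2$. By \eqref{FK}, $4^jV_{j+1}\le e^{s+1}V_j\|w_j\|_{1,2}^2$. Hence
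\[
\int w^4\le256\sum_j16^jV_{j+1}\le256\,e^{s+1}\|w\|_2^2\|w\|_{1,2}^2.
\]

(iv) Since $|\nabla|u||\le|\nabla u|$, we may assume that $u$ is a nonnegative Lipschitz function. For $j\ge0$ let
\[
s_j=\inf\{s\ge0:|\{u>s\}|\le2^{-j}\},\qquad\delta_j=s_{j+1}-s_j,
\]
and let $u_j=\min\{(u-s_j)_+,\delta_j\}$. Then $s_j\le2^{j/2}\|u\|_2$ and $s_j\to\|u\|_\infty$. The set $\{u_j\ne0\}$ has area at most $2^{-j}$. If $\delta_j>0$, the set $\{u_j=\delta_j\}$ has area at least $2^{-j-1}$. So \eqref{GN} gives
\[
2^{-j-1}\delta_j^4\le N2^{-j}\delta_j^2\big(2^{-j}\delta_j^2+\|\nabla u_j\|_2^2\big).
\]
Let $j_0\ge0$ be the least integer with $2^{j_0}\ge4N$. For $j\ge j_0$ it follows that $\delta_j\le2\sqrt N\|\nabla u_j\|_2$. The gradients $\nabla u_j$ are supported on disjoint sets, so
\[
\sum_{j_0\le j<j_0+J}\delta_j\le2\sqrt{NJ}\,\|\nabla u\|_2.
\]
For the remaining terms, use $\|\nabla u_j\|_2\le2^{-j(1/2-1/q)}\|\nabla u\|_q$ and sum the geometric series. Adding $s_{j_0}\le C(N)\|u\|_2$ finishes the proof.
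\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Put $\mathcal P_f=(\vol/\vol_{\bar g})P_f$ and $\mathcal F=(\vol/\vol_{\bar g})F$. In local coordinates, $\mathcal P_fh$ and $\mathcal F$ are sums of smooth functions of $(x,\partial f)$ multiplied by derivatives of $f$ and $h$ of total weight at most three; here $h$ itself has weight zero. At most one factor in each product has order three or four. The others lie in the algebra $H^{l-2}$, which acts on $H^{l-4}$ by multiplication. Hence $f\mapsto\mathcal P_f$ is smooth from $\I^l$ to $L(H^l,H^{l-4})$, and $\mathcal F$ is smooth from $\I^l\times H^l$ to $H^{l-4}$.

The operator $\mathcal P_f$ is a compact perturbation of its principal part, which is elliptic with coefficients in $H^{l-1}$. Freezing coefficients gives
\[
\|h\|_{H^l}\le C\big(\|\mathcal P_fh\|_{H^{l-4}}+\|h\|_{L^2}\big).
\]
Moreover, $\mathcal P_f$ is injective, since $\int\ip{\mathcal P_fh,h}\vol_{\bar g}=G_f(h,h)$. It is therefore bounded below. For smooth $f$ it is invertible, being elliptic, symmetric and positive. An operator that is bounded below and is a norm limit of invertible operators is invertible. So $\mathcal P_f$ is invertible for all $f\in\I^l$, and \eqref{geo} is the smooth equation
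\[
\partial_tf=\mathcal P_f^{-1}\mu,\qquad\partial_t\mu=\tfrac12\mathcal F(f,\mathcal P_f^{-1}\mu).
\]

The statement about the interval of existence follows by the argument of Ebin and Marsden \cite{EM}. Let the data lie in $H^{l+1}$, let $(f_t,h_t)$ be the solution in $H^l$, and let $\varphi_\epsilon$ be the flow of a smooth vector field $Y$ on $M$. The curve $\epsilon\mapsto(f_0,h_0)\circ\varphi_\epsilon$ is $C^1$ in $H^l$. By reparametrization invariance, the solution with these data is $(f_t,h_t)\circ\varphi_\epsilon$. Smooth dependence on the data shows that its $\epsilon$-derivative $(Yf_t,Yh_t)$ lies in $H^l$ and is continuous in $t$. Taking finitely many $Y$ that span $TM$, we see that $(f_t,h_t)$ is continuous in $H^{l+1}$ on the whole interval of existence in $H^l$. The two maximal intervals therefore agree, and induction on $l$ completes the proof.
\end{proof}

\end{document}
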